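\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem*{Example}{Example}
\newtheorem{Prob}{Problem}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\crr}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\va}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Ergodic actions of $L^0$ groups]{Ergodic actions of $L^0$ groups
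and Markov quasi-images of Gaussian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A15, 37A30, 37A35, 22F10, 60G10}

\begin{abstract}
We classify the ergodic probability preserving actions of the group
$L^0(\la,C)$ of measurable maps into a compact metrizable group $C$. Each
of them is, in a unique way, the quotient of a Gaussian action by a compact
group. This determines the Koopman representations of the ergodic actions
of $L^0(\la,\T)$, and it extends the Foia\c{s}--Str\u{a}til\u{a} theorem
from a Kronecker set to the group generated by that set.
\end{abstract}

\maketitle

\section*{Introduction}
Let $C$ be a compact metrizable group and let $\la$ be a non-atomic
probability measure on a standard Borel space. The measurable maps with
values in $C$, with pointwise multiplication and convergence in measure,
form a Polish group $\Gamma=L^0(\la,C)$. An {\em action} of $\Gamma$ is a
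continuous homomorphism $\va\mapsto T_\va$ into the group $\Aut(X,\mu)$ of
automorphisms of a standard probability space. (Such actions are also
called boolean, see \cite{GTW}.) The action is {\em ergodic} if its
{\em Koopman representation} $\pi(\va)f=f\circ T_\va^{-1}$ fixes only the
constants. These actions arise in the study of a single automorphism: the
closed group generated by a Gaussian--Kronecker automorphism is
$L^0(\la,\T)$, see \cite{LPT}.

Examples are provided by the Gaussian construction. Let $V$ be a real
separable Hilbert space carrying a continuous orthogonal representation of
$\Gamma$ without non-zero fixed vectors. Realize $V$ as a space of centered
Gaussian variables which generate a probability space $\Omega_V$. The
representation then extends to an ergodic action $G_V$ on $\Omega_V$. Below,
a {\em Gaussian action} always means an action of this form. If $K$ is a
strongly compact group of orthogonal operators of $V$ commuting with
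$\Gamma$, then the $K$-invariant sets form a factor of $G_V$, which we
denote by $G_V/K$.

Two basic problems of ergodic theory are to classify the ergodic actions of
a given group and to decide which unitary representations they realize, see
e.g.\ \cite{KL}. For $L^0(\la,\T)$, Solecki \cite{So1} described all unitary
representations. This description was applied to generic automorphisms in
\cite{Et} and \cite{So2}. In \cite{So2} Solecki found a spectral condition
which holds for Koopman representations of ergodic actions but not for all
representations. He deduced that the closed group generated by a generic
automorphism is not $L^0(\la,\T)$, which answered a question of Glasner and
Weiss. To our knowledge his necessary condition is the strongest general
result on these Koopman representations, and it leaves both problems open:
\begin{equation}\label{question}
\begin{array}{l}
\mbox{\em What are the ergodic actions of $\Gamma$, and which
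representations}\\
\mbox{\em of $\Gamma$ are their Koopman representations?}
\end{array}
\end{equation}

We answer (\ref{question}) for every $C$. {\em Each ergodic action of
$\Gamma$ is isomorphic to some $G_V/K$, and the pair $(V,K)$ is unique up to
orthogonal equivalence} (Theorem~\ref{main}). The Koopman representations
are therefore exactly the $K$-fixed parts of symmetric Fock spaces
(Corollary~\ref{koopman}).

The theorem has a consequence for $\Z$-actions. Foia\c{s} and
Str\u{a}til\u{a} \cite{FS} proved that an ergodic real stationary process is
Gaussian if its spectral measure is continuous and concentrated on
$E\cup E^{-1}$, where $E$ is a Kronecker set. Parreau \cite{Pa} extended this
to independent Helson sets. We treat the whole group generated by $E$. A
weakly mixing process with spectrum in this group is a function of a
Gaussian system, and the function is a polynomial of degree at most $N$ if
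the spectrum consists of products of at most $N$ powers of points of $E$
(Theorem~\ref{fs}).

One step of the proof is related to the note \cite{FL} of Fr\k{a}czek and Lema\'nczyk. A
system is a {\em Markov quasi-image} of another one if it receives from it an
intertwining Markov operator with dense range. In \cite{FL} such an operator
is built as a convex combination of intertwiners, none of which has dense
range. It is also observed there, on the basis of \cite{LPT}, that a Markov
quasi-image of a system is a factor of an infinite ergodic self-joining of
that system. We apply this observation to the Markov operators from Gaussian
actions into an unknown action. Averaging them shows that the closed
{\em linear} span of their ranges is the $L^2$-space of a factor
(Proposition~\ref{averaging}). Hence we may multiply its elements, and this
allows us to prove by induction that it is the whole space. Since
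independent copies are at our disposal, we do not need the special weights
of \cite{FL}.

The other ingredients have the following origins. The spectral sets of
Section~\ref{sets} are modelled on those of Tsirelson \cite{Ts}, and for
$C=\T$ Lemma~\ref{finite} is contained in \cite{So1}. Lemma~\ref{four} is an
inequality of Bonami's type \cite{Bo}. The use of the fourth moment to detect
Gaussian laws goes back to de Jong \cite{dJ} and to Nualart and Peccati
\cite{NP}. The passage from joinings to factors in Section~\ref{classif}
follows the treatment of Gaussian automorphisms in \cite{Th} and \cite{LPT}.
The closest earlier structure theorems we know are those of Aldous \cite{Al}
and Kallenberg \cite{Ka} on rotatable arrays, where invariance under the
full orthogonal group is assumed.

\section{Spectral sets of a representation of $\Gamma$}\label{sets}
Hilbert spaces, including $L^2$-spaces, are real and separable unless we say
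otherwise. We may assume that $\la$ is the fair coin measure on
$I=\{0,1\}^\N$. A {\em cell of level $m$} is a cylinder of length $m$. The
letters $A,B$ denote clopen subsets of $I$, and $c$ denotes a cell.

Let $\Gamma_A$ be the normal subgroup of maps equal to the identity $e$
outside $A$. Let $\Delta_m$ be the compact group of maps which are constant
on the cells of level $m$. We fix a countable dense subgroup of $C$ and denote
by $\Lambda$ the group of locally constant maps with values in it. Thus
$\Lambda$ is countable and dense in $\Gamma$.

Let $\pi$ be a continuous orthogonal representation of $\Gamma$ on $H$, and
let $Q_A$ be the projection onto the $\Gamma_A$-fixed vectors. By normality
$Q_A$ commutes with $\pi$. The vector $Q_Af$ lies in the closed convex hull of
$\pi(\Gamma_A)f$. It follows that $Q_A$ preserves every closed invariant
subspace, that $Q_AQ_B=Q_{A\cup B}$, and that
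\begin{equation}\label{small}
\|f-Q_Af\|\to0\quad\mbox{as}\quad\la(A)\to0 .
\end{equation}
We write $f_c=f-Q_cf$.

A closed set $S\subset I$, possibly empty, is determined by the cells which it
meets. So the space of closed sets is an inverse limit of finite sets, and
Kolmogorov's theorem gives a projection-valued measure $P$ on it such that
$$
P(S\cap A=\emptyset)=Q_A\quad\mbox{for every }A.
$$
The values of $P$ commute with $\pi$ and preserve closed invariant subspaces.

\begin{Lemma}\label{finite}
The measure $P$ is concentrated on finite sets.
\end{Lemma}
\begin{proof}
Given $f$ and $\varepsilon>0$, choose $0<\delta<1$ so that
$\|P(S\cap A\ne\emptyset)f\|^2<\varepsilon$ whenever $\la(A)<\delta$. Let $A$ be
a random union of cells of level $m$, each taken independently with
probability $\delta/2$. As $m\to\infty$, the probability that $\la(A)<\delta$
tends to $1$, and so does the probability that $A$ meets a given infinite set.
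Averaging over $A$ we get $\|P(S\mbox{ is infinite})f\|^2\le\varepsilon$.
\end{proof}

We say that $f$ has {\em order at most $N$} if $P(|S|>N)f=0$. Vectors of
finite order are dense by Lemma~\ref{finite}. A set with more than $N$ points
meets more than $N$ cells of every high level. Hence $f$ has order at most $N$
provided that
\begin{equation}\label{order}
\begin{array}{l}
\mbox{for all large $m$, $f$ is a finite sum of vectors, each fixed by}\\
\mbox{$\Gamma_{I\setminus B}$ for some union $B$ of at most $N$ cells of level
$m$.}
\end{array}
\end{equation}

A {\em box of length $n\ge1$} is a sequence $\bA=(A_1,\dots,A_n)$ of pairwise
disjoint non-empty clopen sets, called its {\em sides}. Let $[\bA]$ be the
family of sets having exactly one point in each side and no other points. Put
$H_\bA=P([\bA])H$. Every non-empty finite set belongs to one of the countably
many families $[\bA]$.

We identify $a\in C^n$ with the map equal to $a_i$ on $A_i$ and to $e$
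elsewhere. Suppose that all sides are unions of cells of level $m$. Let
$\bc=(c_1,\dots,c_n)$ run over the boxes made of cells $c_i\subset A_i$ of that
level. Then $f\in H_\bA$ is the orthogonal sum of the vectors
$f_\bc=P([\bc])f$. The vector $f_\bc$ is fixed by all maps which are trivial on
$c_1\cup\dots\cup c_n$, so
\begin{equation}\label{step}
\pi(\va)f=\sum_\bc\pi\bigl(\va(c_1),\dots,\va(c_n)\bigr)f_\bc
\quad\mbox{for }\va\in\Delta_m .
\end{equation}

Let $M$ denote a finite-dimensional space of continuous functions on $C$ with
zero Haar integral which is invariant under left and right translations. Let
$H_{\bA,M}$ consist of those $f\in H_\bA$ for which all coefficients
$C^n\ni a\mapsto\langle\pi(a)f,f'\rangle$, $f'\in H$, belong to $M^{\ot n}$. A
vector is {\em elementary} if it belongs to some $H_{\bA,M}$.

\begin{Lemma}\label{elementary}
The space $H_{\bA,M}$ is closed and $\Gamma$-invariant. The projection of
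$H_\bA$ onto it has the form $\int_{C^n}k(a)\pi(a)\,da$ with $k$ continuous.
These projections converge strongly to the identity of $H_\bA$ as $M$
increases.
\end{Lemma}
\begin{proof}
The space is closed and is preserved by $C^n$ and by the values of $P$. By
(\ref{step}) it is preserved by $\bigcup_m\Delta_m$, hence by $\Gamma$.

If $f\in H_\bA$ is fixed by the $i$-th copy of $C$, then (\ref{step}) shows
that it is fixed by $\Gamma_{A_i}$, so $f=Q_{A_i}f=0$. Thus the irreducible
representations of $C^n$ occurring in $H_\bA$ are non-trivial in each
coordinate. The remaining assertions follow from the Peter--Weyl theorem.
\end{proof}

Recall that $L^2(\Omega_V)=\bigoplus_{k\ge0}V^{\odot k}$, where the symmetric
tensor power $V^{\odot k}$ is the {\em $k$-th chaos}, see \cite{Ja}.

\begin{Lemma}\label{gauss}
In $G_V$ the $\sigma$-algebra of $\Gamma_A$-invariant sets is generated by
$Q_AV$. In particular $G_V$ is ergodic. Every function of order at most $N$
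belongs to $\bigoplus_{k\le N}V^{\odot k}$.
\end{Lemma}
\begin{proof}
Consider a finite-dimensional $\Gamma_A$-invariant subspace of $V$. By
(\ref{small}), the projections $Q_c$ are equal to the identity on it for all
cells $c\subset A$ of a high level, and hence so is $Q_A$. Therefore
$(\Id-Q_A)V$ has no non-zero subspace of this kind. Consequently its tensor
product with any representation has no non-zero $\Gamma_A$-fixed vector, since
such a vector is a Hilbert--Schmidt intertwiner. So the projection onto the
$\Gamma_A$-fixed vectors of $V^{\ot k}$ is $Q_A^{\ot k}$. This proves the first
two assertions.

It also shows that for $f=v_1\ot\dots\ot v_k$ with $\|v_j\|=1$, the measure
$\langle P(\cdot)f,f\rangle$ is the law of the union of $k$ independent random
sets with laws $\langle P(\cdot)v_j,v_j\rangle$. These sets are finite and
non-empty. By (\ref{small}) each of them contains a given point with
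probability zero, so they are a.s.\ disjoint. Hence $P(|S|<k)$ vanishes on
$V^{\ot k}$.
\end{proof}

\section{Elementary functions are conditionally Gaussian}\label{cond}
In this section $\pi$ is the Koopman representation of an ergodic action on
$H=L^2(X,\mu)$. Then $Q_A$ is the conditional expectation with respect to the
$\sigma$-algebra $\ci_A$ of $\Gamma_A$-invariant sets. Since
$Q_AQ_{I\setminus A}=Q_I$ is the projection onto the constants,
\begin{equation}\label{indep}
\ci_A\mbox{ and }\ci_{I\setminus A}\mbox{ are independent.}
\end{equation}

\begin{Lemma}\label{four}
For each $M$ there is $\kappa$ such that $\|f\|_4^4\le\kappa^n\|f\|_2^4$ for
every box $\bA$ of length $n$ and every $f\in H_{\bA,M}$.
\end{Lemma}
\begin{proof}
Choose $\kappa\ge3$ so that $\int w^4\le\kappa(\int w^2)^2$ for $w\in M$. Let
$M_i$ be the space of functions on $\Delta_m$ of the form
$\va\mapsto\sum_{c\subset A_i}w_c(\va(c))$, where $w_c\in M$. Under Haar
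measure the summands are independent and centered, so
$$
\int\Bigl(\sum_cw_c\Bigr)^4=\sum_c\int w_c^4+3\sum_{c\ne c'}\int w_c^2\int
w_{c'}^2\le\kappa\Bigl(\sum_c\int w_c^2\Bigr)^2 .
$$
The spaces $M_i$ depend on disjoint groups of coordinates. By Minkowski's
integral inequality, the same estimate holds on $M_1\ot\dots\ot M_n$ with the
constant $\kappa^n$.

By (\ref{step}), $(\pi(\va)f)(x)$ has a jointly measurable version
$\Psi(\va,x)$ on $\Delta_m\times X$ with $\Psi(\cdot,x)\in M_1\ot\dots\ot M_n$.
The function $s_m(x)=\int\Psi(\va,x)^2\,d\va$ is the conditional expectation
of $f^2$ with respect to the $\Delta_m$-invariant sets. These $\sigma$-algebras
decrease, and their intersection is trivial by ergodicity. Hence
$s_m\to\|f\|_2^2$ a.e. Let $t>\|f\|_2^2$. The set $\{s_m\le t\}$ is
$\Delta_m$-invariant, so
$$
\int_{\{s_m\le t\}}f^4\,d\mu=\int_{\{s_m\le t\}}\int\Psi(\va,x)^4\,d\va\,
d\mu(x)\le\kappa^nt^2 .
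$$
Now apply Fatou's lemma and let $t$ decrease to $\|f\|_2^2$.
\end{proof}

In particular, the product of two elementary functions $f,f'$ belongs to $H$.
It has finite order, as we see by applying (\ref{order}) to
$ff'=\sum f_\bc f'_{\bc'}$.

\begin{Lemma}\label{clt}
Let $f$ be a finite sum of elementary functions whose boxes all have $A$ as a
side. Then, conditionally on $\ci_A$, the function $f$ is centered Gaussian with
variance $Q_A(f^2)$.
\end{Lemma}
\begin{proof}
We have $f=\sum_cf_c$, where $c$ runs over the cells of level $m$ in $A$. The
function $f_c$ is fixed by $\Gamma_{A\setminus c}$, and $Q_Af_c=0$. If $h_c$ are
bounded functions fixed by $\Gamma_{A\setminus c}$, then applying the
operators $Q_c$ one after another gives $Q_A(\prod_ch_c)=\prod_cQ_Ah_c$. Hence
the $f_c$ are conditionally independent given $\ci_A$.

For each elementary summand $g$ of $f$, Lemma~\ref{four} and (\ref{small}) give
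$$
\sum_c\|g_c\|_4^4\le\kappa^n\|g\|_2^2\max_c\|g_c\|_2^2\to0\quad\mbox{as }
m\to\infty .
$$
So $\sum_cQ_A(f_c^4)\to0$ a.e.\ along a subsequence. The conditional law of $f$
does not depend on $m$, and Lyapunov's central limit theorem shows that it is
Gaussian.
\end{proof}

\begin{Lemma}\label{bounded}
A bounded function of finite order is constant.
\end{Lemma}
\begin{proof}
Suppose that $h$ is bounded and non-constant, and that $N\ge1$ is the least
bound for its order. Then $P([\bA])h\ne0$ for some box of length $N$. A set
with at most $N$ points which meets every $A_i$ belongs to $[\bA]$. So
$P([\bA])h=\prod_i(\Id-Q_{A_i})h$, and this function is bounded.
Lemma~\ref{elementary} now yields a non-zero bounded elementary function,
contrary to Lemma~\ref{clt}.
\end{proof}

We always represent the countable group $\Lambda$ by point transformations.
A measure-preserving action of $\Lambda$ which is continuous for the topology of
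$\Gamma$ extends to $\Gamma$, because automorphism groups are Polish. For
$\va\in\Gamma$ let $\va_A$ be equal to $\va$ on $A$ and to $e$ elsewhere. Let
$\mu=\int\mu_\omega\,d\mu(\omega)$ be the disintegration over $\ci_A$. It is the
ergodic decomposition of the action $\Lambda\ni\va\mapsto T_{\va_A}$.

\begin{Lemma}\label{components}
For a.e.\ $\omega$ this action of $\Lambda$ on $(X,\mu_\omega)$ extends to an
ergodic action $X_\omega$ of $\Gamma$. Suppose that $g\in H_\bB$, where $r$
sides of $\bB$ lie in $A$ and the others are disjoint from $A$. Then $g$ has
order at most $r$ in $X_\omega$ for a.e.\ $\omega$.
\end{Lemma}
\begin{proof}
Choose countably many elementary functions, each side of which lies in $A$ or
is disjoint from $A$, so that together with the constants they span a dense
subspace of $H$. They also span a dense subspace of $L^2(\mu_\omega)$ for a.e.\
$\omega$. (Approximate the indicators of a countable generating algebra with
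summable errors.) So it is enough to fix one such $g\in H_{\bB,M}$ and to show
that for a.e.\ $\omega$
\begin{equation}\label{cont}
\|\pi(\va)g-g\|_{L^2(\mu_\omega)}\to0\quad\mbox{as }\va\to e\mbox{ in }
\Lambda\cap\Gamma_A .
\end{equation}
Maps supported off the sides of $\bB$ fix $g$. By the triangle inequality we may
thus assume that $\va$ is supported on one side, say $B_1\subset A$. Let
$\pi_1$ be the corresponding representation of $C$.

Put $\delta(a)=\sup\{|w(a)-w(e)|:\,w\in M,\ \|w\|_\infty\le1\}$. Then
$\delta\le2$, and $\delta(a)\to0$ as $a\to e$. If all $\pi_1$-coefficients of a
vector $u$ lie in $M$, then $\|\pi_1(a)u-u\|_2\le\delta(a)\|u\|_2$. This
applies to $u=\mathbf 1_Yg_c$ for all $Y\in\ci_A$ and $c\subset B_1$. Hence
$$
Q_A\bigl((\pi_1(a)g_c-g_c)^2\bigr)\le\delta(a)^2Q_A(g_c^2).
$$
For $\va\in\Delta_m$ we have
$\pi(\va)g-g=\sum_{c\subset B_1}(\pi_1(\va(c))g_c-g_c)$. The summands are
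conditionally orthogonal given $\ci_A$, since $Q_c$ annihilates the one indexed
by $c$ and fixes the others. Write $\tau(c)=\|g_c\|_2^2$ and
$\tau_\omega(c)=Q_A(g_c^2)(\omega)$, and omit the cells with $\tau(c)=0$. We
obtain
\begin{equation}\label{cs}
\|\pi(\va)g-g\|^2_{L^2(\mu_\omega)}\le
\Bigl(\sum_c\delta(\va(c))^4\tau(c)\Bigr)^{1/2}
\Bigl(\sum_c\frac{\tau_\omega(c)^2}{\tau(c)}\Bigr)^{1/2}.
\end{equation}
For a.e.\ $\omega$ this holds for all the countably many $\va$ and $m$ in
question.

Both $\tau$ and $\tau_\omega$ are additive, so the last sum in (\ref{cs})
increases with $m$. By Lemma~\ref{four} its integral is at most
$\sum_c\|g_c\|_4^4/\tau(c)\le\kappa^n\|g\|_2^2$. Hence it is bounded in $m$ for
a.e.\ $\omega$. For $\varepsilon>0$ the first sum is at most
$\varepsilon^4\|g\|_2^2+16\|g-Q_Dg\|_2^2$, where
$D=\{\delta\circ\va>\varepsilon\}$. By (\ref{small}) the first sum therefore
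tends to zero as $\va\to e$. This proves (\ref{cont}).

For the last assertion, decompose $g$ according to the cells of level $m$ which
contain the $r$ points of $S\cap A$. Each summand is fixed by
$\Lambda\cap\Gamma_{A\setminus B}$, where $B$ is the union of these $r$ cells.
This holds $\mu$-a.e., hence $\mu_\omega$-a.e.\ for a.e.\ $\omega$. So in
$X_\omega$ the summand is fixed by $\Gamma_{I\setminus B}$, and (\ref{order})
applies.
\end{proof}

\section{Averaging Markov operators which come from Gaussian actions}
\label{markov}
A {\em joining} of countably many actions of $\Gamma$ is a joining of the
corresponding actions of $\Lambda$. The diagonal action is continuous on each
coordinate, so it extends to $\Gamma$. Almost all ergodic components of a
joining of ergodic actions are again joinings. An operator $\Phi$ between
$L^2$-spaces is {\em Markov} if it is positive and
$\Phi\mathbf1=\mathbf1$, $\Phi^*\mathbf1=\mathbf1$. As usual, joinings of two
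actions correspond bijectively to Markov operators intertwining their Koopman
representations. We call these operators {\em Markov intertwiners}.

A {\em Gaussian subspace} of an ergodic action is a closed invariant subspace
$V\subset L^2(X,\mu)$ consisting of centered Gaussian variables. The factor
which it generates is isomorphic to $G_V$.

\begin{Prop}\label{joinings}
In an ergodic action, the closed span of countably many Gaussian subspaces
$V_j$ is a Gaussian subspace. Hence every ergodic joining of countably many
Gaussian actions is a Gaussian action.
\end{Prop}
\begin{proof}
Limits in $L^2$ of Gaussian variables are Gaussian. By Lemmas~\ref{finite}
and~\ref{elementary} it is therefore enough to consider a finite sum $f$ of
elementary functions, each lying in some $V_j$, whose sides are all cells of
one level.

List these cells as $c_1,\dots,c_L$. Let $f^{(t)}$ be the sum of those summands
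whose last side in this list is $c_t$. Then $f=\sum_tf^{(t)}$, and
$f^{(1)},\dots,f^{(t-1)}$ are $\ci_{c_t}$-measurable. By Lemma~\ref{clt}, given
$\ci_{c_t}$ the function $f^{(t)}$ is centered Gaussian with variance
$h_t=Q_{c_t}((f^{(t)})^2)$. The function $h_t$ has finite order.

Each summand $v$ of $f^{(t)}$ lies in some $V_j$ and satisfies $Q_{c_t}v=0$. We
can compute $Q_{c_t}(v^2)$ inside the factor generated by $V_j$, where
Lemma~\ref{gauss} gives $Q_{c_t}(v^2)=\|v\|_2^2$. So $h_t$ is bounded, and by
Lemma~\ref{bounded} it is constant. Thus $f^{(t)}$ is Gaussian and independent
of $f^{(1)},\dots,f^{(t-1)}$. It follows that $f$ is Gaussian.
\end{proof}

For an ergodic action on $(X,\mu)$, let $\crr(X)$ be the closed linear span of
the ranges of all Markov intertwiners $L^2(\Omega_V)\to L^2(X,\mu)$, where $G_V$
runs over all Gaussian actions.

\begin{Prop}\label{averaging}
There is an invariant $\sigma$-algebra $\ca$ such that $\crr(X)=L^2(\ca)$. The
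action on $\ca$ is a factor of a Gaussian action.
\end{Prop}
\begin{proof}
By separability, $\crr(X)$ is spanned by the ranges of a sequence of Markov
intertwiners $\Phi_j:L^2(\Omega_{V_j})\to L^2(X,\mu)$. Put $V=\bigoplus_jV_j$,
so that $G_V$ is the product of the $G_{V_j}$. Let $\Pi_j$ be the conditional
expectation onto the $j$-th coordinate. The convex combination
$$
J=\sum_{j\ge1}2^{-j}\,\Phi_j\Pi_j
$$
is a Markov intertwiner. If $u$ has zero mean and depends only on the $j$-th
coordinate, then $Ju=2^{-j}\Phi_ju$. So the range of $J$ is dense in $\crr(X)$.
Let $\ca$ be the $\sigma$-algebra generated by this range. Then
$\crr(X)\subset L^2(\ca)$.

We continue with the argument of \cite{LPT} recalled in \cite[Section~4]{FL}.
Disintegrate the joining given by $J$ over $X$, so that
$Ju(x)=\int u\,d\eta_x$. Consider the joining
$\int\delta_x\ot\eta_x^{\ot\N}\,d\mu(x)$ on $X\times\Omega_V^\N$. By the law of
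large numbers, for $u$ in a countable dense family of bounded functions,
$$
Ju(x)=\lim_{N\to\infty}\frac1N\sum_{i=1}^Nu(y_i)\quad\mbox{for a.e. }
(x,y_1,y_2,\dots).
$$
The same is true in almost every ergodic component. In such a component $\ca$
is contained in the $\sigma$-algebra generated by the $y_i$. By
Proposition~\ref{joinings} the latter carries a Gaussian action $G_{V'}$. So
$\ca$ is a factor of $G_{V'}$. The conditional expectation is a Markov
intertwiner from $L^2(\Omega_{V'})$ onto $L^2(\ca)$, whence
$L^2(\ca)\subset\crr(X)$.
\end{proof}

\section{Every ergodic action is a factor of a Gaussian action}
\label{induction}
We now show that the operator $J$ constructed above has dense range.

\begin{Prop}\label{dense}
For every ergodic action of $\Gamma$ we have $\crr(X)=L^2(X,\mu)$.
\end{Prop}
\begin{proof}
We prove by induction on $n$, for all ergodic actions at once, that $\crr(X)$
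contains the functions of order at most $n$. By Lemma~\ref{finite} this is
sufficient. For $n=0$ these functions are the constants.

Assume that the claim holds for $n-1$ and fails for $n$ in some action. The
projection onto the invariant space $\crr(X)^\perp$ commutes with $P$. So
$P(|S|=n)$ does not vanish on $\crr(X)^\perp$. By Lemma~\ref{elementary} there
are a box $\bA$ of length $n$ and a space $M$ such that
$$
Z=H_{\bA,M}\cap\crr(X)^\perp\ne\{0\}.
$$
The space $Z$ is closed and invariant. We will show that
\begin{equation}\label{moment}
\int f^4\,d\mu=3\|f\|_2^4\quad\mbox{for every }f\in Z.
\end{equation}

Let us first see why this gives a contradiction. Put $h=Q_{A_1}(f^2)$. By
Lemma~\ref{clt}, $\int f^4=3\int h^2$, while $\int h=\|f\|_2^2$. So
(\ref{moment}) forces $h$ to be constant, and then $f$ is Gaussian. Thus $Z$ is
a Gaussian subspace. The inclusion of the factor generated by $Z$ is a Markov
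intertwiner, so $Z\subset\crr(X)$, which is absurd.

To prove (\ref{moment}), decompose $f=\sum_\bc f_\bc$ at a high level $m$. Each
$f_\bc$ lies in $Z$, hence in $L^4$, and
\begin{equation}\label{expand}
\int f^4\,d\mu=\sum_{\bc^1,\dots,\bc^4}\int
f_{\bc^1}f_{\bc^2}f_{\bc^3}f_{\bc^4}\,d\mu .
\end{equation}
If a cell $c$ is a side of exactly one of the four boxes, then the term
vanishes, because $Q_c$ annihilates one factor and fixes the other three.

Call a term {\em degenerate at $i$} if $c^1_i=c^2_i=c^3_i=c^4_i$. Let
$D\subset\{1,\dots,n\}$ be non-empty. For a choice $u$ of cells in the sides
$A_i$, $i\in D$, let $f_u\in Z$ be the sum of those $f_\bc$ for which $\bc$
extends $u$. The terms which are degenerate at all $i\in D$ add up to
$$
\sum_u\|f_u\|_4^4\le\kappa^n\sum_u\|f_u\|_2^4\le
\kappa^n\|f\|_2^2\max_c\|f_c\|_2^2 .
$$
By (\ref{small}) this tends to zero as $m\to\infty$. By inclusion and
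exclusion, so does the sum of all terms which are degenerate at some $i$.

In each remaining term and for each $i$, the cells $c^1_i,\dots,c^4_i$ form two
different pairs. So $i$ determines one of the three pairings of $\{1,2,3,4\}$.
By (\ref{indep}), the terms in which all $i$ determine the same pairing add up
to
$$
3\sum\|f_\bc\|_2^2\,\|f_{\bc'}\|_2^2 ,
$$
where the sum is over the pairs $(\bc,\bc')$ without a common side. The omitted
pairs have total weight at most $n\|f\|_2^2\max_c\|f_c\|_2^2$. So this
expression tends to $3\|f\|_2^4$.

It remains to show that a term vanishes if two different pairings occur in it.
Let $B$ be the union of the sides of $\bc^1$. None of $\bc^2,\bc^3,\bc^4$ is
equal to $\bc^1$, so each of them has at most $n-1$ sides in $B$. Consider the
actions $X_\omega$ given by Lemma~\ref{components} for the set $B$. By
Proposition~\ref{averaging}, $\crr(X_\omega)=L^2(\ca_\omega,\mu_\omega)$ for some
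$\sigma$-algebra $\ca_\omega$. For a.e.\ $\omega$ the functions
$f_{\bc^2},f_{\bc^3},f_{\bc^4}$ have order at most $n-1$ in $X_\omega$. By the
induction hypothesis they are $\ca_\omega$-measurable, and hence so is their
product.

We claim that $f_{\bc^1}$ is orthogonal to $\crr(X_\omega)$ in $L^2(\mu_\omega)$
for a.e.\ $\omega$. This function is measurable with respect to
$\ci_{I\setminus B}$. Let $q:X\to Y$ be the factor map determined by this
invariant $\sigma$-algebra. The elements $\va$ and $\va_B$ act in the same way on
$Y$, and (\ref{indep}) gives $q_*\mu_\omega=q_*\mu$ for a.e.\ $\omega$. So $Y$ is
a factor both of $X$ and of $X_\omega$. Let
$\Phi:L^2(\Omega_V)\to L^2(\mu_\omega)$ be a Markov intertwiner. Composing it with
the conditional expectation onto $Y$, we get a Markov intertwiner $\Phi'$ with
values in $L^2(Y)\subset L^2(X,\mu)$. Since $f_{\bc^1}\perp\crr(X)$,
$$
\int f_{\bc^1}\,\Phi u\,d\mu_\omega=\int f_{\bc^1}\,\Phi'u\,d\mu=0
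\quad\mbox{for every }u\in L^2(\Omega_V).
$$
This proves the claim.

Thus the conditional expectation of $f_{\bc^1}$ with respect to $\ca_\omega$ is
zero. All four functions belong to $L^4(\mu_\omega)$ for a.e.\ $\omega$, so their
product has zero integral with respect to $\mu_\omega$. Integrating over $\omega$
we see that the term vanishes. Letting $m\to\infty$ in (\ref{expand}) we obtain
(\ref{moment}).
\end{proof}

\section{The classification}\label{classif}
For a contraction $R:V\to V'$ let $\Exp(R)=\bigoplus_kR^{\odot k}$ be its second
quantization, see \cite{Ja}. It is a Markov operator, and $\Exp$ respects
products and adjoints. If $R$ intertwines the representations, then $\Exp(R)$
corresponds to the joining in which $V$ and $V'$ are jointly Gaussian with
covariance $\langle Rv,v'\rangle$. This joining is ergodic by Lemma~\ref{gauss}.
By Proposition~\ref{joinings} every ergodic joining of $G_V$ and $G_{V'}$ is of
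this kind.

The intertwining contractions form a compact metrizable space in the weak
operator topology. The ergodic decomposition now shows that each Markov
intertwiner $\Phi:L^2(\Omega_V)\to L^2(\Omega_{V'})$ can be written as
\begin{equation}\label{random}
\Phi=\E\Exp(R),
\end{equation}
where $R$ is a random intertwining contraction {\em whose law is uniquely
determined by} $\Phi$. For the projection $\Pi_K$ onto the $K$-invariant
functions, this law is the Haar measure of $K$.

\begin{Th}\label{main}
Every ergodic action of $\Gamma=L^0(\la,C)$ is isomorphic to an action $G_V/K$.
Two such actions $G_V/K$ and $G_{V'}/K'$ are isomorphic if and only if there is
an orthogonal intertwiner $W$ of $V$ onto $V'$ such that $WKW^{-1}=K'$. Every
isomorphism between them is the restriction of $\Exp(W)$ for such a $W$.
\end{Th}
\begin{proof}
By Propositions~\ref{averaging} and~\ref{dense}, the given action is a factor of
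some $G_{V_1}$. Let $\Pi=\E\Exp(R)$ be the conditional expectation onto this
factor, and let $R'$ be an independent copy of $R$. Since $\Pi^2=\Pi=\Pi^*$,
uniqueness in (\ref{random}) shows that $R'R$ and $R^*$ have the same law as $R$.

The positive operator $D=\E(\Id-R^*R)$ commutes with $\Gamma$. Put $V=\ker D$.
For every $v\in V_1$,
$$
\E\langle DRv,Rv\rangle=\E\|Rv\|^2-\E\|R'Rv\|^2=0,
$$
so $Rv\in V$ a.s. For $v\in V$ we have $\|Rv\|=\|v\|$ a.s. By separability, a.s.\
$R$ maps $V_1$ into $V$ and is isometric on $V$. The same holds for $R^*$. Hence
a.s.\ $R$ vanishes on $V^\perp$ and is an orthogonal operator of $V$.

The law of $R|_V$ is thus an idempotent probability measure on the Polish group
of orthogonal operators of $V$ commuting with $\Gamma$. An idempotent
probability measure on a Polish group is the Haar measure of a compact subgroup
\cite[Chapter~III, Theorem~3.1]{Par}. Call this subgroup $K$. Then $\Pi$ is the
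projection onto the $K$-invariant functions in $L^2(\Omega_V)$, so the factor is
$G_V/K$.

Now let an isomorphism of $G_V/K$ onto $G_{V'}/K'$ be given. Composing it with
$\Pi_K$ we get a Markov intertwiner $\Phi=\E\Exp(R)$ with $\Phi^*\Phi=\Pi_K$ and
$\Phi\Phi^*=\Pi_{K'}$. Let $R_1,R_2$ be independent copies of $R$. Then
$R_1^*R_2$ and $R_2R_1^*$ are Haar distributed on $K$ and $K'$ respectively. As
these products of contractions are orthogonal, $R$ and $R^*$ are a.s.\
isometries.

By Fubini's theorem there is an orthogonal intertwiner $W$ such that $W^*R\in K$
and $RW^*\in K'$ a.s. Then $R_1^*R_2\in W^*K'W$ and $R_2R_1^*\in WKW^*$ a.s. Haar
measures have full support, so $WKW^*=K'$. Since $R\in WK$ a.s., we also have
$\Phi=\Phi\Pi_K=\Exp(W)\Pi_K$. Conversely, every $W$ as in the statement clearly
gives an isomorphism.
\end{proof}

This answers the first part of (\ref{question}). The second part, and a
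criterion for disjointness, follow.

\begin{Cor}\label{koopman}
{\rm(a)} A unitary representation of $\Gamma$ is the (complex) Koopman
representation of an ergodic action if and only if it is equivalent to the
complexification of $\bigoplus_{k\ge0}(V^{\odot k})^K$ for some pair $(V,K)$.

{\rm(b)} The actions $G_V/K$ and $G_{V'}/K'$ are disjoint if and only if there is
no non-zero intertwiner from $V$ to $V'$.
\end{Cor}
\begin{proof}
Part (a) is immediate from Theorem~\ref{main}. Joinings of factors lift to the
extensions, so (\ref{random}) gives the sufficiency in (b).

Conversely, let $R\neq0$ be an intertwining contraction. By averaging we find
positive injective trace class operators $b$ on $V$ and $b'$ on $V'$ commuting
with $K$ and $K'$ respectively. They define functions in the second chaos which
are invariant under these groups. In the joining $\Exp(R)$ the covariance of
these functions is a positive multiple of $\operatorname{tr}(RbR^*b')>0$.
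\end{proof}

\section{Processes with spectrum in the group generated by a Kronecker set}
\label{kronecker}
An orthogonal operator $W$ of $V$ determines a {\em Gaussian automorphism} $S_W$
of $\Omega_V$, with Koopman operator $\Exp(W)$. It is weakly mixing if $W$ has no
non-zero finite-dimensional invariant subspace. If $W$ normalizes a compact
group $K$ of orthogonal operators, then $S_W/K$ denotes the factor formed by the
$K$-invariant sets.

\begin{Prop}\label{commute}
Assume that an ergodic automorphism $T$ commutes with an ergodic action of
$\Gamma$. Then the isomorphism of this action with $G_V/K$ carries $T$ to
$S_W/K$ for some weakly mixing Gaussian automorphism $S_W$.
\end{Prop}
\begin{proof}
Theorem~\ref{main} provides $W$ normalizing $K$. Suppose that $p$ is the
projection onto a non-zero finite-dimensional $W$-invariant subspace. Then
$\int_Kkpk^{-1}\,dk$ is a non-zero symmetric Hilbert--Schmidt operator commuting
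with $K$ and $W$. It defines a non-constant $T$-invariant function in the second
chaos, which contradicts ergodicity.
\end{proof}

We write $\T$ multiplicatively. A compact set $E\subset\T$ is a {\em Kronecker
set} if every continuous function $E\to\T$ is a uniform limit of characters
$x\mapsto x^n$. Such a set is totally disconnected and generates freely an
abelian group $\langle E\rangle$, see \cite[Chapter~5]{Ru}. So each
$z\in\langle E\rangle$ has a unique expression $z=\prod_{x\in E}x^{k_x(z)}$ in
which the set $\supp z=\{x:\,k_x(z)\ne0\}$ is finite. This set depends on $z$ in
a Borel way. Indeed, for fixed non-zero exponents the product map is continuous
and injective on any product of disjoint clopen subsets of $E$, and countably
many of the images cover $\langle E\rangle\setminus\{1\}$.

\begin{Th}\label{fs}
Let $T$ be a weakly mixing automorphism generated by the process
$(f\circ T^n)_{n\in\Z}$, where $f\neq0$ is a real centered square integrable
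function. Assume that the spectral measure $\sigma_f$ is concentrated on
$\langle E\rangle$ for a Kronecker set $E$. Then $T$ is isomorphic to a factor
$S_W/K$ of a weakly mixing Gaussian automorphism. If $|\supp z|\le N$ for
$\sigma_f$-a.e.\ $z$, then the isomorphism carries $f$ into
$\bigoplus_{k=1}^NV^{\odot k}$.
\end{Th}
\begin{proof}
The measure $\sigma_f$ has no atom at $1$. Define a finite measure $\nu$ on $E$ by
$$
\nu(Y)=\int\frac{|Y\cap\supp z|}{|\supp z|}\,d\sigma_f(z).
$$
If $x^{n_j}\to\va(x)$ for $\nu$-a.e.\ $x$, then
\begin{equation}\label{symbol}
z^{n_j}\to\prod_x\va(x)^{k_x(z)}\quad\mbox{for $\sigma_f$-a.e. }z .
\end{equation}
Passing to subsequences, we see that $x^{n_j}\to1$ in measure implies
$f\circ T^{n_j}\to f$, and hence $T^{n_j}\to\Id$. The characters are dense in
$L^0(\nu,\T)$. So the map $x^n\mapsto T^n$ extends to an action of this group.

Write $L^0(\nu,\T)=L^0(\nu',\T)\times\T^D$, where $\nu'$ is the non-atomic part of
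$\nu$ and $D$ is the set of atoms. On the $L^0(\nu',\T)$-invariant sets, $T$ acts
as an element of the compact group $\T^D$, so it has discrete spectrum there. By
weak mixing these sets are trivial. Hence $\nu'\ne0$, and the group
$\Gamma=L^0(\nu',\T)$ acts ergodically and commutes with $T$.
Proposition~\ref{commute} gives the first assertion.

For the second, identify $(E\setminus D,\nu')$, after normalization, with
$(I,\la)$. Decompose $f$ by spectral projections of $T$, according to the set of
cells of level $m$ met by $\supp z$. By (\ref{symbol}), each summand is fixed by
all $\va\in\Gamma$ which are trivial on these at most $N$ cells. So $f$ has order
at most $N$ by (\ref{order}), and Lemma~\ref{gauss} applies.
\end{proof}

\begin{Remark}
Weak mixing was needed only because of the atoms of $\nu$. If $\nu$ is
non-atomic, then ergodicity is enough. With $N=1$ we then recover the theorem of
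Foia\c{s} and Str\u{a}til\u{a}, which was not used in the proof.
\end{Remark}

\begin{Remark}
A generic automorphism is disjoint from all weakly mixing Gaussian
automorphisms, see \cite{LPR}. By Proposition~\ref{commute} it is therefore
disjoint from every ergodic automorphism which commutes with an ergodic action of
some $L^0(\la,C)$. This strengthens the answer given in \cite{So2} to the question
of Glasner and Weiss.
\end{Remark}

\section{Concluding remarks and problems}
The group $K$ cannot be omitted from Theorem~\ref{main}. By uniqueness, $G_V/K$
is isomorphic to a Gaussian action only when $K$ is trivial.

Non-ergodic actions are not covered, and they cannot be reduced to ergodic ones by
decomposition. For example, if $C$ is non-trivial and $\Gamma$ acts on $I\times C$
by $(x,a)\mapsto(x,\va(x)a)$, then no ergodic component of the action of $\Lambda$
extends to $\Gamma$. This is why Lemma~\ref{components} requires a proof.

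Compactness of $C$ is needed as well.

\begin{Example}
The group $L^0(\la,\Z)$ acts on the infinite measure space $I\times\Z$ by
$(x,n)\mapsto(x,n+\va(x))$. There is no invariant set of finite positive measure,
so the Poisson suspension is ergodic. By (\ref{order}), the centered number of
points in $I\times\{0\}$ has order at most $1$, and it is not Gaussian. The proofs
of Lemmas~\ref{finite} and~\ref{gauss} do not use compactness. Hence this
suspension is not a factor of any $G_V$.
\end{Example}

\begin{Prob}
Let $C$ be locally compact and second countable. Is every ergodic action of
$L^0(\la,C)$ a factor of the product of a Gaussian action and a Poisson
suspension?
\end{Prob}

\begin{Prob}
Does Theorem~\ref{fs} hold for the independent Helson sets considered in
\cite{Pa}?
\end{Prob}

\end{document}
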